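\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{df}{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\La}{\Lambda}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A criterion for Schauder estimates on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D\subset\R^d$ be an arbitrary bounded open set and let $\La^s$ be the H\"older--Zygmund space of order $s\ge1$, $s\ne2$. We determine when the Dirichlet problem on $D$ preserves $\La^s$. For $s>2$, this happens exactly when $D$ has a defining function in $\La^s$ whose Hessian, at each critical boundary point, is nonzero and has a positivity cone of exponent greater than $s$. For $1\le s<2$, the criterion balances the flatness of $D$ against the moments of harmonic measure. We also show that real analyticity is preserved only if the boundary is analytic and nonsingular.
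\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic definitions}

\subsubsection{H\"older--Zygmund spaces}
Let $s>0$ and let $k$ be the integer part of $s$. We write $\PP_k$ for the real polynomials on $\R^d$, $d\ge2$, of degree at most $k$, and $|f|_{x,r}$ for the supremum of $|f|$ over the open ball $B(x,r)$. If $B$ is a ball or the whole space, put
\[
[f]_{s,B}=\sup_{B(x,r)\subset B}\ \inf_{P\in\PP_k}r^{-s}|f-P|_{x,r}.
\]
The space $\La^s(B)$ consists of the continuous functions with finite norm $\sup_B|f|+[f]_{s,B}$, and $\La^s=\La^s(\R^d)$. This is the H\"older space $C^{k,s-k}$ if $s$ is not an integer, and the Zygmund space otherwise.

\subsubsection{The Dirichlet problem}
By a \textit{domain} we mean a nonempty bounded open set $D\subset\R^d$, connected or not. For $s\le2$, we put $L=\Delta$. For $s>2$, we allow any uniformly elliptic operator
\[
L=\sum a_{ij}\partial_i\partial_j+\sum a_i\partial_i+a_0,\qquad a_0\le0,
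\]
with real coefficients in $\La^{s-2}$ and symmetric matrix $A=(a_{ij})$.

\begin{df}
A domain $D$ has property $(S_s)$ if, for every $g\in\La^s$, there exists $u\in\La^s$ such that $Lu=0$ in $D$ and $u=g$ on $\partial D$.
\end{df}

By the maximum principle and the closed graph theorem, $u$ can then be chosen to satisfy the Schauder estimate $\|u\|_{\La^s}\le C\|g\|_{\La^s}$. For $s>2$, property $(S_s)$ is equivalent to the solvability in $\La^s$ of the problem
\begin{equation}\label{e:P}
Lu=f\ \text{ in }D,\qquad u=0\ \text{ on }\partial D
\end{equation}
for all $f\in\La^{s-2}$. To see this, take $f=-Lg$ in one direction, and first solve $Lv=f$ in a large ball in the other.

\subsubsection{Defining functions and quadratic cones}
Given a quadratic form $q$, put $\Gamma(q)=\{q>0\}$. Let $\lambda(q)$ be the first Dirichlet eigenvalue of $-\Delta_S$ on $\Sigma(q)=\Gamma(q)\cap S^{d-1}$, where $\Delta_S$ is the spherical Laplacian. The \textit{exponent} $\gamma(q)\ge0$ of the cone is given by
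\[
\gamma(q)\,(\gamma(q)+d-2)=\lambda(q).
\]
If the cone is empty, then $\gamma(q)=\infty$.

\begin{df}
A function $\psi\in\La^s$, $s>2$, is a defining function for $D$ if $\psi>0$ in $D$ and $\psi=0$ on $\partial D$. A point $z\in\partial D$ is critical if $\nabla\psi(z)=0$. At such a point, we put
\[
q_z(y)=\tfrac12\bigl\langle \nabla^2\psi(z)A(z)^{1/2}y,\ A(z)^{1/2}y\bigr\rangle .
\]
\end{df}

\subsubsection{Flatness and harmonic measure}
Let $\omega^y$ be the harmonic measure of $D$ at $y$. For $x\in\partial D$ and $r>0$, put
\[
m_s(x,r)=\sup_{y\in D\cap B(x,r)}\int_{\partial D}|\zeta-x|^s\,d\omega^y(\zeta).
\]
Let $\beta(x,r)$ be the least $b\in[0,1]$ such that, for some unit vector $e$,
\begin{equation}\label{e:flat}
\{y\in B(x,r):(y-x)\cdot e>br\}\subset D\cap B(x,r)\subset\{y:(y-x)\cdot e\ge-br\}.
\end{equation}
This is the usual Reifenberg-type distance from $D$ to a half-space.

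\subsection{Theorems of Kellogg, Schauder and Aikawa}
Wiener \cite{W} described the domains on which continuous data have continuous solutions. We consider the same problem for the smoothness classes. The classical sufficient condition is as follows.

\begin{thm}[Kellogg \cite{Ke}, Schauder \cite{Sc}; see {\cite[Ch.\,6, 8]{GT}}]\label{t:KS}
If $s>1$ is not an integer, then every domain with boundary of class $\La^s$ has property $(S_s)$.
\end{thm}

This condition is not necessary. Regularity near corners, edges and conical points is the subject of an extensive theory; see \cite{Ko,MP,Gr,Da} and, for pointwise estimates on cones, \cite{Li}. The special role of quadratic cones appears there in Dauge's notion of injectivity modulo polynomials \cite{Da}. Outward cusps are treated in \cite{Da2}, and analytic regularity at singular boundary points in \cite{BS}. These works prescribe the type of singularity in advance. Converse results in Sobolev spaces are obtained in \cite{MS} for domains bounded by graphs.

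For general domains and $s<1$, the problem was solved by Aikawa.

\begin{thm}[\cite{Ai}]\label{t:Ai}
Let $0<s<1$ and let $D$ be connected and regular for the Dirichlet problem. Then $D$ has property $(S_s)$ if and only if $m_s(x,r)\le Cr^s$ for all $x\in\partial D$ and $r>0$.
\end{thm}

Aikawa also proved that no such domain preserves the Lipschitz class, so the Zygmund class is the natural choice at $s=1$. For $s\ge1$, the condition of Theorem~\ref{t:Ai} fails even in a ball, and we know of no published criterion for general domains. Below we give one for every $s\ge1$ except $s=2$. In particular, all the spaces $C^{k,\alpha}$ with $k\ge1$ and $0<\alpha<1$ are covered.

\subsection{Main theorems}

\begin{thm}\label{t:A}
Let $s>2$. A domain $D$ has property $(S_s)$ if and only if there exists a function $\psi$ such that
\begin{enumerate}
\item[(i)] $\psi\in\La^s$ is a defining function for $D$;
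\item[(ii)] $q_z\ne0$ and $\gamma(q_z)>s$ at every critical point $z\in\partial D$.
\end{enumerate}
In this case, the solution of \eqref{e:P} with $f=-1$ can be taken as $\psi$.
\end{thm}

Since a sector of opening $\vartheta$ has exponent $\pi/\vartheta$, the planar case is explicit.

\begin{cor}
Let $d=2$, $L=\Delta$ and $s>2$. A domain has property $(S_s)$ if and only if it has a defining function in $\La^s$ whose Hessian eigenvalues $\mu_1\ge\mu_2$ satisfy
\[
\mu_2<0,\qquad \mu_1<|\mu_2|\tan^2\frac{\pi}{2s}
\]
at every critical boundary point.
\end{cor}

\begin{thm}\label{t:B}
Let $1\le s<2$. A domain $D$ has property $(S_s)$ if and only if there exists a constant $C$ such that
\begin{equation}\label{e:B}
\beta(x,r)\,m_s(x,r)\le Cr^s,\qquad x\in\partial D,\ r>0.
\end{equation}
\end{thm}

In the analytic category, no singularities are allowed.

\begin{thm}\label{t:C}
The following properties of a domain $D$ are equivalent:
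\begin{enumerate}
\item[(i)] for every real entire function $g$, there exists a function $u$, real analytic near $\Dbar$ and harmonic in $D$, such that $u=g$ on $\partial D$;
\item[(ii)] $\partial D$ is a nonsingular real analytic hypersurface, and $D$ lies locally on one side of it.
\end{enumerate}
\end{thm}

\begin{rem}
Condition (ii) of Theorem~\ref{t:A} implies $\Delta q_z<0$ (Lemma~\ref{l:cone}), so the set $\{q_z\ge0\}$ contains no half-space. Hence, for $s>2$, a $C^1$ domain has property $(S_s)$ only if its boundary is of class $\La^s$. This is a converse to Theorem~\ref{t:KS}.
\end{rem}

\begin{rem}
The singular set may be large. Let $G\subset\R^{d-1}$ be any bounded open set, and let $h\in C^\infty(\R^{d-1})$ be positive in $G$ and vanish to infinite order off $G$. Then $\{x_d^2<h(x')\}$ satisfies the conditions of Theorem~\ref{t:A}, with critical set $\partial G\times\{0\}$. On the other hand, for $d\ge3$ and $s>2$, no convex polyhedron has property $(S_s)$. Indeed, at a vertex, $q_z$ would vanish on three distinct hyperplanes.
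\end{rem}

\begin{rem}
For a ball and small $r$, the quantity $m_s(x,r)$ is of order $r$ if $s>1$, and of order $r\log\frac1r$ if $s=1$. Where harmonic measure behaves in this way, \eqref{e:B} means that $\beta\le Cr^{s-1}$ or $\beta\le C/\log\frac1r$, respectively. At scales where $D$ is far from a half-space, \eqref{e:B} becomes Aikawa's condition.
\end{rem}

\begin{rem}
We obtain no criterion for $s=2$. In that case, a defining function need not have a Hessian, while the affine approximation used for Theorem~\ref{t:B} is too coarse.
\end{rem}

\subsection{Notation and organization of the paper}
Section~2 collects the auxiliary lemmas. Theorems~\ref{t:A}, \ref{t:B} and \ref{t:C} are proved in Sections 3, 4 and 5, respectively.

We rely on several known techniques. Approximation of solutions by polynomials at all scales goes back to Campanato; see also Caffarelli \cite{Ca}. Products of a fixed positive solution and a polynomial serve as approximants in \cite{DS}. The map $P\mapsto\Delta(qP)$ is Fischer's operator; see \cite{KS}. For integer $s$, we use telescoping estimates for the top coefficients of approximating polynomials, and test functions for which these coefficients grow logarithmically, as in \cite[Sec.\,2]{VD}.

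We abbreviate $B(0,r)$ to $B_r$. The relation $X\lesssim Y$ stands for $X\le CY$ with $C$ independent of the points and radii involved, and $X\approx Y$ stands for a two-sided bound.

\section{Auxiliary results}

\subsection{Standard facts}
The following properties are used freely; see \cite{Tr,JW,BL}. The space $\La^s(B_1)$ consists of the restrictions of functions in $\La^s$. It is an algebra, and it embeds compactly in $C^j(\overline{B}_1)$ for $j<s$. The spaces $\La^s$ form a real interpolation scale. For $s>1$, differentiation maps $\La^s$ to $\La^{s-1}$, and local diffeomorphisms of class $\La^s$ have inverses of the same class and preserve $\La^\sigma$, $0<\sigma\le s$. If $s$ is an integer and $f\in\La^s$, then the remainder in the Taylor formula of order $s-1$ is $O(r^s\log\frac1r)$ as $r\to0$.

We also record a simple observation about a defining function $\psi$:
\begin{equation}\label{e:conn}
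\text{a connected subset of $\{\psi>0\}$ that meets $\Dbar$ lies in $D$.}
\end{equation}
Indeed, such a set does not meet $\partial D$.

\subsection{Extension from a closed set}
Let $x,x'\in\Dbar$. We call $(x,r)$ and $(x',r')$ \textit{neighbors} if $|x-x'|\le r/2$ and $r\le r'\le2r$. A pair $(x,r)$ is \textit{thick} if $D\cap B(x,r/4)$ contains a ball of radius $cr$, where $c>0$ is fixed. The next lemma is a form of the Whitney-type theorem of Jonsson and Wallin \cite{JW}.

\begin{lem}\label{l:ext}
Let $u$ be a function on $\Dbar$, let $E\subset\Dbar$ be compact and let $r_0>0$. Suppose that polynomials $U_{x,r}\in\PP_k$, $x\in E$, $0<r\le r_0$, satisfy
\begin{enumerate}
\item[(a)] $|u-U_{x,r}|\lesssim r^s$ on $\Dbar\cap B(x,r)$;
\item[(b)] $|U_{x,r}-U_{x',r'}|_{x,r}\lesssim r^s$ for any two neighbors, neither of which is thick.
\end{enumerate}
Then $u$ agrees on $E$ with a function in $\La^s$.
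\end{lem}

\begin{proof}
If one of two neighbors is thick, then $D\cap B(x,r)\cap B(x',r')$ contains a ball of radius $cr$. By (a) and the equivalence of norms on $\PP_k$, estimate (b) therefore holds for all neighbors.

Put $r_j=2^{-j}r_0$ and choose a maximal $(r_j/32)$-separated set $\{x_{j,i}\}_i$ in $E$. Take smooth functions $\varphi_{j,i}\ge0$, supported in $B(x_{j,i},r_j/8)$, with $|\partial^\alpha\varphi_{j,i}|\lesssim r_j^{-|\alpha|}$ and with sum $1$ on the $(r_j/32)$-neighborhood of $E$. By (a), the functions $u_j=\sum_i\varphi_{j,i}U_{x_{j,i},r_j}$ tend to $u$ on $E$. On the $(r_j/64)$-neighborhood of $E$,
\[
u_{j+1}-u_j=\sum_{i,l}\varphi_{j+1,i}\,\varphi_{j,l}\,\bigl(U_{x_{j+1,i},r_{j+1}}-U_{x_{j,l},r_j}\bigr),
\]
and only neighbors contribute. Multiply this difference by a standard cutoff function that is supported in that neighborhood and equals $1$ on $E$. The product $v_j$ satisfies $|\partial^\alpha v_j|\lesssim r_j^{s-|\alpha|}$ for $|\alpha|\le k+1$.

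The sum $u_0+\sum v_j$ equals $u$ on $E$. On a ball of radius $r$, replace $v_j$ by its Taylor polynomial of degree $k$ if $r_j\ge r$, and by zero otherwise. The total error is $O(r^s)$, so the sum belongs to $\La^s$.
\end{proof}

\subsection{Estimates away from critical points}

\begin{lem}\label{l:cl}
Let $s>2$, let $G$ be open and $0\in\overline G$. Suppose that $\varphi>0$ in $G\cap B_1$, $\varphi=0$ on $\partial G\cap B_1$, and
\[
\|\varphi\|_{\La^s(B_1)}\le K,\qquad \varphi(0)+|\nabla\varphi(0)|\ge1/K.
\]
Then there exist $c,C>0$, depending only on $d$, $s$, $K$ and on the ellipticity and the $\La^{s-2}(B_1)$ norms of the coefficients of $L$, with the following properties.
\begin{enumerate}
\item[(a)] For $r\le1$, the set $G\cap B_r$ contains a ball of radius $cr$.
\item[(b)] Let $w$ be continuous on $\overline G\cap B_1$, $|w|\le1$ and $w=0$ on $\partial G\cap B_1$. Let $Lw=h$ in $G\cap B_1$, where $\|h\|_{\La^{s-2}(B_1)}\le1$. Then $w$ agrees on $\overline G\cap B_c$ with a function of norm at most $C$ in $\La^s$.
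\end{enumerate}
\end{lem}

\begin{proof}
We argue as in \eqref{e:conn}. If $\varphi(0)\ge1/(2K)$, then $G$ contains a ball of definite size about the origin. Otherwise, $\varphi$ can be taken as a coordinate in a neighborhood of definite size, and $G=\{\varphi>0\}$ there. This gives (a). For noninteger $s$, part (b) is now the local Schauder estimate \cite[Ch.\,6]{GT}.

Let $s$ be an integer. We already control $w$ in $\La^{s-1/2}$. Straighten the boundary; the coefficients stay in $\La^{s-2}$. After a linear change of variables and a fixed dilation, $L$ differs from $\Delta$ by an operator whose coefficients are small in $\La^{s-2}$. On a smooth domain, the Dirichlet Laplacian is an isomorphism from $\La^s$ onto $\La^{s-2}$, by interpolation between the orders $s\pm\frac12$. Since $\La^{s-2}$ is an algebra, the same holds for the perturbed operator. If $\chi$ is a cutoff function, then $L(\chi w)$ is controlled in $\La^{s-2}$, and the corresponding solution is $\chi w$ by the maximum principle.
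\end{proof}

\subsection{Quadratic cones}

\begin{lem}\label{l:cone}
Let $q\ne0$ be a quadratic form and $2<t<\gamma(q)$. Then
\begin{enumerate}
\item[(a)] $\Delta q<0$;
\item[(b)] the map $P\mapsto\Delta(qP)$ is a bijection of $\PP_{m-2}$ for $2\le m\le t$;
\item[(c)] there exist $\eps>0$ and a function $\Phi$, homogeneous of degree $t$, smooth and positive off the origin, such that
\[
\Delta\Phi=-|y|^{t-2}\quad\text{on }\{q(y)\ge-\eps|y|^2\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Sigma=\Sigma(q)$ and $\lambda_t=t(t+d-2)$. If $\Delta q\ge0$, then $\Sigma\ne\varnothing$ and $-\Delta_Sq\le2dq$. Testing with $q$, we obtain $\gamma(q)\le2$. This proves (a).

For (b), it suffices to exclude nonzero homogeneous harmonic polynomials $qP$ of degree at most $t$. If $\Sigma\ne\varnothing$, such a polynomial is a Dirichlet eigenfunction on $\Sigma$ with eigenvalue at most $\lambda_t<\lambda(q)$, which is impossible. If $q\le0$, we use the argument of Brelot and Choquet: the spherical harmonic $qP$ is orthogonal to $P$, so $\int_{S^{d-1}}qP^2=0$ and $P=0$.

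To prove (c), put $\Sigma_\eps=\{q>-2\eps\}\cap S^{d-1}$. We claim that the first eigenvalue of $\Sigma_\eps$ exceeds $\lambda_t$ for small $\eps$. Otherwise, the normalized eigenfunctions have a nonzero weak limit in $H^1(S^{d-1})$ that vanishes a.e.\ off $\Sigma$ and has Rayleigh quotient at most $\lambda_t$. Then $\Sigma\ne\varnothing$, and $q$ is indefinite by (a). Thus $\Sigma$ is a smooth domain away from the kernel of $q$, which has codimension at least two and hence zero capacity. So the limit belongs to $H_0^1(\Sigma)$, contrary to $\lambda(q)>\lambda_t$.

Consequently, the equation $-\Delta_S\phi-\lambda_t\phi=1$ has a positive smooth solution in $\Sigma_\eps$. Modify it off the set $\{q\ge-\eps\}$ to obtain a positive smooth function on the sphere, and put $\Phi(y)=|y|^t\phi(y/|y|)$.
\end{proof}

\subsection{Estimates for harmonic functions}
For a bounded Borel function $g$ on $\partial D$, define $Hg$ on $\Dbar$ by $Hg(y)=\int g\,d\omega^y$ in $D$ and $Hg=g$ on $\partial D$. In any open subset $G$ of $D$, the function $Hg$ is the integral of its values on $\partial G$ against the harmonic measure of $G$; see \cite[Ch.\,6]{AG}. Hence the comparisons below need no regularity of $D$.

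\begin{lem}\label{l:growth}
Let $1\le s<2$, $\|g\|_{\La^s}\le1$, $x\in\partial D$ and $r>0$. Then
\[
|Hg-g|\lesssim r^s+m_s(x,r)\quad\text{on }\Dbar\cap B(x,r).
\]
\end{lem}

\begin{proof}
Let $x=0$ and $R_j=2^jr$. Choose affine functions $\ell_j$ with $|g-\ell_j|_{0,R_j}\le R_j^s$, and put $h_j=\ell_{j+1}-\ell_j$. On $\partial D$, we have a finite decomposition
\[
g-\ell_0=g_0+\sum_{j\ge0}h_j\mathbf 1_{\{|\zeta|>R_j\}},\qquad |g_0(\zeta)|\lesssim r^s+|\zeta|^s.
\]
Since $h_j$ is harmonic,
\[
v_j:=H\bigl(h_j\mathbf 1_{\{|\zeta|>R_j\}}\bigr)=h_j-H\bigl(h_j\mathbf 1_{\{|\zeta|\le R_j\}}\bigr).
\]
So $|v_j|\lesssim R_j^s$ on $D\cap\overline B_{R_j}$, and $v_j=0$ on $\partial D\cap\overline B_{R_j}$. The function $\phi_j(y)=\log^+(2|y|/R_j)$ is subharmonic, hence $H\phi_j\ge\log2$ on $D\cap\partial B_{R_j}$. By comparison, $|v_j|\lesssim R_j^sH\phi_j$ in $D\cap B_{R_j}$. Finally, $\sum_jR_j^s\phi_j(\zeta)\lesssim|\zeta|^s$, and therefore
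\[
|Hg-\ell_0|\lesssim r^s+H(|\zeta|^s)\quad\text{in }D\cap B_r.\qedhere
\]
\end{proof}

\begin{lem}\label{l:flat}
Let $0<\theta<1/16$ and let \eqref{e:flat} hold with $x=0$, $r=1$, $b=\theta^2$. Let $v=Hg$ satisfy $|v|\le N$ on $\Dbar\cap B_1$ and $|v|\le\eta$ on $\partial D\cap B_1$. Then, for some $\mu\in\R$,
\[
|v(y)-\mu\,y\cdot e|\le C_0\theta^2N+\eta\quad\text{on }\Dbar\cap B_\theta,
\]
where $C_0$ depends only on $d$.
\end{lem}

\begin{proof}
Let $N=1$ and $G=D\cap B_{3/4}$. Write $v=v_0+v_1$ in $G$, where $v_0$ and $v_1$ carry the boundary values on $\partial G\cap\partial D$ and on $\partial G\cap D$, respectively. Then $|v_0|\le\eta$. Comparison with the harmonic measure of the curved part of the boundary of $B_{3/4}\cap\{y\cdot e>-b\}$ gives
\[
|v_1(y)|\lesssim y\cdot e+b,\qquad y\in G\cap B_{1/2}.
\]
Thus $v_1=O(b)$ on the flat part of the boundary of the half-ball $B(2be,1/4)\cap\{y\cdot e>2b\}$. In this half-ball, $v_1$ differs by $O(b)$ from a harmonic function that is bounded by $1$ and vanishes on the flat part. By reflection, the latter function is $\mu(y\cdot e-2b)+O(|y-2be|^2)$ with $|\mu|\lesssim1$. This proves the estimate for $y\cdot e>2b$. At the remaining points of $\Dbar\cap B_\theta$, we have $|y\cdot e|\le2b$ and $|v|\le\eta+Cb$.
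\end{proof}

\section{Proof of Theorem~\ref{t:A}}

\subsection{Main auxiliary construction}\label{s:main}
Let $\psi$ satisfy (i) and (ii), and let $\|f\|_{\La^{s-2}}\le1$.

First, \eqref{e:P} has a solution $u\in C(\Dbar)\cap C^2(D)$. Indeed, $L\psi(z)=\Delta q_z<0$ at the critical points. By compactness, for large $K$, the function $\Psi=1-e^{-K\psi}$ satisfies
\[
L\Psi=K\bigl(L\psi-K\langle A\nabla\psi,\nabla\psi\rangle\bigr)<0\quad\text{on }\partial D.
\]
So $L\Psi\le-c<0$ near $\partial D$. The solutions of \eqref{e:P} on smooth open sets exhausting $D$ are uniformly bounded \cite[Theorem~3.7]{GT}, hence bounded by $C\Psi$. A subsequence converges to the required function $u$.

Fix a critical point $z$. After an affine change of variables, $z=0$ and $A(0)=I$. Put $q=q_0$, fix $t$ with $s<t<\gamma(q)$, and take $\eps$ and $\Phi$ from Lemma~\ref{l:cone}. For $x\in\Dbar$, define
\[
\rho(x)=\psi(x)^{1/2}+|\nabla\psi(x)|,\qquad \psi_{x,r}(y)=r^{-2}\psi(x+ry).
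\]
Let $L_{x,r}$ be the operator with coefficients $a_{ij}(x+ry)$, $ra_i(x+ry)$, $r^2a_0(x+ry)$.

Given $M\ge1$ and $0<\delta<1$, we call a pair $(x,r)$, $r>0$, \textit{conical} if
\[
x\in\Dbar\cap B_\delta,\qquad M\rho(x)\le r\le\delta.
\]
If $M$ is large and $\delta$ is small, then for all conical pairs the function $\psi_{x,r}$ is as close to $q$ in $C^2(\overline B_1)$ as we wish, and the coefficients of $L_{x,r}$ are uniformly close on $B_1$ to those of $\Delta$. So we can fix $M$ and $\delta$ such that the following three statements hold for all conical pairs.

\begin{enumerate}
\item[(C1)] $L\psi\le\frac12\Delta q<0$ in $B(x,\delta)$.
\item[(C2)] If $y\in D$ and $r\le|y-x|\le\delta$, then $q(y-x)\ge-\eps|y-x|^2$ and
\[
L[\Phi(\cdot-x)](y)\le-\tfrac12|y-x|^{t-2}.
\]
\item[(C3)] Let $\Pi_{x,r}$ be the orthogonal projection of $L^2(B(x,r))$ onto $\PP_{k-2}$. For $P\in\PP_{k-2}$,
\[
|P|_{x,r}\approx|\Pi_{x,r}L(\psi P)|_{x,r}\approx|L(\psi P)|_{x,r}\approx|L(\psi P)|_{x,r/2}.
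\]
\end{enumerate}
For (C2), note that $(x,|y-x|)$ is conical and $\psi(y)>0$. For (C3), note that, after rescaling, $P\mapsto L(\psi P)$ is a small perturbation of the bijection in Lemma~\ref{l:cone}(b).

By (C3), there is a unique $P_{x,r}\in\PP_{k-2}$ such that
\[
h_{x,r}:=f-L(\psi P_{x,r})\quad\text{satisfies}\quad\Pi_{x,r}h_{x,r}=0.
\]

\begin{lem}\label{l:res}
For every conical pair $(x,r)$ and $r\le R\le\delta$,
\begin{gather}
[\psi P_{x,r}]_{s,B(x,r)}+[h_{x,r}]_{s-2,B(x,r)}\lesssim1,\label{e:semi}\\
|h_{x,r}|_{x,R}\lesssim r^{s-t}R^{t-2},\qquad |P_{x,r}|_{x,\delta}\lesssim r^{s-t}.\label{e:res}
\end{gather}
\end{lem}

\begin{proof}
For $P=\sum p_\alpha(y-x)^\alpha\in\PP_{k-2}$, put
\[
\langle P\rangle_r=\sum_{|\alpha|<s-2}|p_\alpha|+r^{1/2}\sum_{|\alpha|=s-2}|p_\alpha|.
\]
The second sum is present only for integer $s$. We claim that
\begin{equation}\label{e:mon}
[\psi P]_{s,B(x,r)}+[L(\psi P)]_{s-2,B(x,r)}\lesssim\langle P\rangle_r.
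\end{equation}
It suffices to consider $P=(y-x)^\alpha$. The left-hand side is then bounded, by the algebra property. If $|\alpha|=s-2$, so that $s\ge3$, it equals
\[
[\psi_{x,r}y^\alpha]_{s,B_1}+[L_{x,r}(\psi_{x,r}y^\alpha)]_{s-2,B_1}.
\]
Here $\psi_{x,r}$ differs by $O(r^{1/2})$ in $\La^s(B_1)$ from its quadratic Taylor polynomial $T$, which has bounded coefficients. The coefficients of $L_{x,r}$ differ by $O(r^{1/2})$ in $\La^{s-2}(B_1)$ from those of $L_x=\sum a_{ij}(x)\partial_i\partial_j$. The seminorms vanish on $Ty^\alpha\in\PP_k$ and on $L_x(Ty^\alpha)\in\PP_{k-2}$, so \eqref{e:mon} follows.

We drop the index $x$ in $P_{x,r}$, $h_{x,r}$ and $\Pi_{x,r}$, and put $N_r=1+\langle P_r\rangle_r$. Since $\Pi_rh_r=0$, estimate \eqref{e:mon} gives
\begin{equation}\label{e:hr}
|h_r|_{x,r}\lesssim r^{s-2}[h_r]_{s-2,B(x,r)}\lesssim r^{s-2}N_r.
\end{equation}
Let $r\le r'\le\min\{2r,\delta\}$. Then $\Pi_rL(\psi(P_r-P_{r'}))=\Pi_rh_{r'}$. By (C3) and \eqref{e:hr},
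\begin{equation}\label{e:step}
|P_r-P_{r'}|_{x,r}\lesssim r^{s-2}N_{r'}.
\end{equation}
So the coefficients of index $\alpha$ differ by at most $Cr^{s-2-|\alpha|}N_{r'}$, and
\[
N_r\le(1+Cr^\kappa)N_{r'},
\]
where $\kappa=s-k$ for noninteger $s$ and $\kappa=1/2$ for integer $s$. By (C3), $N_\delta\lesssim1$. The product of the factors $1+Cr^\kappa$ over dyadic scales converges, hence $N_r\lesssim1$. This proves \eqref{e:semi}.

Now sum \eqref{e:step} over the scales $\tau=2^jr\le R$:
\[
|P_r-P_R|_{x,R}\lesssim\sum_\tau\tau^{s-2}\Bigl(\frac R\tau\Bigr)^{k-2}\lesssim R^{s-2}\log\frac{2R}r\lesssim r^{s-t}R^{t-2}.
\]
Taking $R=\delta$, we obtain the second estimate in \eqref{e:res}. The first one follows from the identity $h_r=h_R-L(\psi(P_r-P_R))$, together with \eqref{e:hr} and (C3) for the pair $(x,R)$.
\end{proof}

\begin{lem}\label{l:main}
For every conical pair $(x,r)$,
\[
|u-\psi P_{x,r}|\lesssim r^s\quad\text{on }\Dbar\cap B(x,r).
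\]
\end{lem}

\begin{proof}
The function $w=u-\psi P_{x,r}$ vanishes on $\partial D$, and $Lw=h_{x,r}$ in $D$. By \eqref{e:res}, on $D\cap\overline{B}(x,\delta)$ we have
\[
|w|\lesssim r^{s-t},\qquad |Lw(y)|\lesssim W(y):=r^{s-2}+r^{s-t}|y-x|^{t-2}.
\]
Consider the barrier
\[
V(y)=r^{s-t}\Phi(y-x)+Kr^{s-2}\psi(y).
\]
It is of class $C^2$ and nonnegative on $\Dbar$, and $V\gtrsim r^{s-t}$ on $\Dbar\cap\partial B(x,\delta)$. In $B(x,r)$, we have $|L[\Phi(\cdot-x)]|\lesssim r^{t-2}$. Combining this with (C1) and (C2), we obtain $LV\le-W/2$ in $D\cap B(x,\delta)$ for a sufficiently large $K$ independent of $(x,r)$. By the maximum principle, $|w|\lesssim V$ there. It remains to note that $\psi\lesssim r^2$, and hence $V\lesssim r^s$, in $B(x,r)$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:A}: sufficiency}
By a partition of unity, it suffices to show that $u$ agrees on $\Dbar$ with a function in $\La^s$ near each point of $\Dbar$. Away from the critical points, this follows from Lemma~\ref{l:cl}. So consider the critical point of Section~\ref{s:main}. Put $E=\Dbar\cap\overline B_{\delta'}$, where $\delta'<\delta$ is so small that $M\rho\le\delta$ on $E$. We verify the hypotheses of Lemma~\ref{l:ext} with $r_0=\delta$.

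Suppose that $(x,r)$ is conical. By \eqref{e:semi}, we can choose $U_{x,r}\in\PP_k$ with
\[
|\psi P_{x,r}-U_{x,r}|_{x,r}\lesssim r^s.
\]
Lemma~\ref{l:main} gives hypothesis (a).

Suppose that $r<M\rho$, where $\rho=\rho(x)$. The function $\varphi=\psi_{x,\rho}$ is bounded in $\La^s(B_1)$, and $\varphi(0)^{1/2}+|\nabla\varphi(0)|=1$. Thus Lemma~\ref{l:cl} applies to $G=\rho^{-1}(D-x)$ and $L_{x,\rho}$ with uniform constants. By its part (a), the pair $(x,r)$ is thick. Put $w=u-\psi P_{x,M\rho}$. By Lemmas~\ref{l:res} and \ref{l:main}, part (b) applies to a fixed multiple of $\rho^{-s}w(x+\rho y)$. So, for $r\le c\rho$, the function $w$ differs on $\Dbar\cap B(x,r)$ by $O(r^s)$ from a polynomial in $\PP_k$. For $c\rho<r<M\rho$, the same is true with the zero polynomial. Adding an approximation of $\psi P_{x,M\rho}$ given by \eqref{e:semi}, we obtain $U_{x,r}$ satisfying (a).

It remains to check (b) for two conical neighbors. Both balls contain $B(x,r/2)$. By (C3) and \eqref{e:res},
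\[
|P_{x,r}-P_{x',r'}|_{x,r}\lesssim|h_{x,r}-h_{x',r'}|_{x,r/2}\lesssim r^{s-2}.
\]
Since $|\psi|_{x,r}\lesssim r^2$, the polynomial $U_{x,r}-U_{x',r'}$ is $O(r^s)$ on $B(x,r/2)$, and hence on $B(x,r)$. This proves sufficiency.

\subsection{Proof of Theorem~\ref{t:A}: necessity}\label{s:nec}
Assume $(S_s)$, and let $\psi\in\La^s$ solve \eqref{e:P} with $f=-1$. By the maximum principle, $\psi$ is a defining function. Let $z$ be critical. As before, assume that $z=0$ and $A(0)=I$, and put $q=q_0$. By continuity, $\Delta q=-1$. If $q\le0$, then $\gamma(q)=\infty$. So let $q$ be indefinite.

\begin{lem}\label{l:tan}
There is a component $\Gamma_0$ of $\Gamma(q)$ such that every compact subset of $\Gamma_0$ lies in $r^{-1}D$ for small $r$. Moreover, $\operatorname{dist}(y,r^{-1}\partial D)\to0$ as $r\to0$ for every $y\in\partial\Gamma_0$.
\end{lem}

\begin{proof}
Choose a unit vector $e$ with $q(e)>0$, and $\delta>0$ such that $\partial_e^2\psi>0$ in $B_{2\delta}$. Take $x_j\in D$ with $x_j\to0$. Passing to a subsequence and changing the sign of $e$ if necessary, we may assume that $\partial_e\psi(x_j)\ge0$. Then $\psi>0$ on $[x_j,x_j+\delta e]$. By \eqref{e:conn}, these segments lie in $D$, so $\delta e\in\Dbar$. Also $\psi>0$ on $(0,\delta e]$, hence this segment lies in $D$.

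Let $\Gamma_0$ be the component containing $e$. Every compact subset of $\Gamma_0$ lies in a connected one that contains $e$. Since $\psi_{0,r}\to q$ locally uniformly, \eqref{e:conn} gives the first claim. Each $y\in\partial\Gamma_0$ is a limit of points of $\Gamma_0$ and of points of $\{q<0\}$. Points of the latter set are outside $r^{-1}D$ for small $r$, and the second claim follows.
\end{proof}

A polynomial that vanishes on $\partial\Gamma_0$ is divisible by $q$. Indeed, if $q$ has rank two, then $\partial\Gamma_0$ contains open pieces of both hyperplanes forming $\{q=0\}$. Otherwise, $q$ is irreducible and $\partial\Gamma_0$ contains a piece of a hypersurface.

We use the following blow-up argument. Let $u\in\La^s$ solve \eqref{e:P}, let $r_j\to0$, and let $N_j\ge r_j^s$ satisfy $|u|_{0,r_j}\lesssim N_j$. The functions $u(r_jy)/N_j$ are bounded on $B_1$ and have seminorms $O(r_j^s/N_j)$. So a subsequence converges in $C^2_{\mathrm{loc}}(\R^d)$ to a function $U$. By Lemma~\ref{l:tan},
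\begin{equation}\label{e:blow}
U=0\ \text{ on }\partial\Gamma_0,\qquad \Delta U(y)=\lim_j\frac{r_j^2f(r_jy)}{N_j}\ \text{ in }\Gamma_0.
\end{equation}
If $N_j/r_j^s\to\infty$, then $U\in\PP_k$, and $q$ divides $U$.

\begin{lem}\label{l:fis}
No nonzero harmonic polynomial in $\PP_k$ is divisible by $q$.
\end{lem}

\begin{proof}
We use induction on the degree $m\le k$; the cases $m=0,1$ are trivial. Suppose that the claim holds in degrees below $m$. By counting dimensions, it suffices to show that every homogeneous polynomial $P$ of degree $m-2$ has the form $\Delta(qQ)$ with a polynomial $Q$. Put
\[
\begin{aligned}
f&=P, & N(r)&=r^m &&\text{if } m<s,\\
f&=P\log\tfrac1{|y|}, & N(r)&=r^m\log\tfrac1r &&\text{if } m=s.
\end{aligned}
\]
After a cutoff far from $\Dbar$, we have $f\in\La^{s-2}$. In the second case, this holds because $f$ differs from $P\log\frac1r$ by $O(r^{s-2})$ on $B_r$, and its derivatives of order $s-1$ are $O(|y|^{-1})$.

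Let $u\in\La^s$ solve \eqref{e:P}. If the Taylor polynomial of $u$ of order $m-1$ at the origin were nonzero, then by \eqref{e:blow} its lowest term would be harmonic and divisible by $q$, contrary to the induction hypothesis. Hence $|u|_{0,r}\lesssim N(r)$ for small $r$. The blow-up with $N_j=N(r_j)$ gives a polynomial $U=qQ$ such that $\Delta U=P$.
\end{proof}

Now let $u\in\La^s$ solve \eqref{e:P} with $f=-|y|^{s-2}$ on $\Dbar$. Then $u\ge0$ in $D$. We have $|u|_{0,r}\lesssim r^s$, since otherwise a blow-up with $N_j=|u|_{0,r_j}$ would give a polynomial excluded by Lemma~\ref{l:fis}. Taking $N_j=r_j^s$, we obtain a function $U$ such that
\[
0\le U\le C|y|^s,\qquad \Delta U=-|y|^{s-2}\quad\text{in }\Gamma_0.
\]
The averages $T^{-1}\int_0^Te^{-s\tau}U(e^\tau y)\,d\tau$ have the same two properties. Along a sequence $T\to\infty$, they converge locally uniformly in $\Gamma_0$ to a homogeneous solution $|y|^s\phi(y/|y|)$. Thus, on $\Gamma_0\cap S^{d-1}$, we have $0<\phi\le C$ and
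\[
-\Delta_S\phi=s(s+d-2)\phi+1\ge\bigl(s(s+d-2)+C^{-1}\bigr)\phi.
\]
By Barta's inequality, the first Dirichlet eigenvalue of this set is at least $\inf(-\Delta_S\phi/\phi)$, which exceeds $s(s+d-2)$. Since $\Gamma(q)=\Gamma_0\cup(-\Gamma_0)$, we conclude that $\gamma(q)>s$. This proves necessity.

\section{Proof of Theorem~\ref{t:B}}

\subsection{Proof of Theorem~\ref{t:B}: sufficiency}
Assume \eqref{e:B}. Let $\|g\|_{\La^s}\le1$ and $u=Hg$. Choose affine functions $\ell_{x,r}$ such that $|g-\ell_{x,r}|_{x,r}\le r^s$. For $x\in\Dbar$, put
\[
\mathcal E(x,r)=r^{-s}\min_{\ell\in\PP_1}\ \sup_{\Dbar\cap B(x,r)}|u-\ell|.
\]
We first prove that $\mathcal E$ is bounded. Fix $\theta<1/16$ with $4C_0\theta^{2-s}\le1/2$, where $C_0$ is the constant in Lemma~\ref{l:flat}. We claim that
\begin{equation}\label{e:iter}
\mathcal E(x,\theta r)\le\tfrac12\mathcal E(x,r)+C,\qquad x\in\partial D.
\end{equation}
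Let $x=0$, and write $\mathcal E$, $\beta$, $m$ for $\mathcal E(0,r)$, $\beta(0,r)$, $m_s(0,r)$. If $\beta\ge\theta^2$, then $m\lesssim r^s$ by \eqref{e:B}, and Lemma~\ref{l:growth} gives $\mathcal E(0,\theta r)\lesssim1$.

Let $\beta<\theta^2$, let $e$ be the corresponding vector in \eqref{e:flat}, and let $\ell$ attain the minimum in the definition of $\mathcal E$. Write
\[
\ell-\ell_{0,r}=a\,y\cdot e+\ell',\qquad \partial_e\ell'=0.
\]
By Lemma~\ref{l:growth}, the left-hand side is $O(r^s+m)$ on $D\cap B_r$. This set contains a ball of radius $r/4$, so $|a|r\lesssim r^s+m$. By \eqref{e:B},
\[
|a\,y\cdot e|\le|a|\beta r\lesssim r^s\quad\text{on }\partial D\cap B_r.
\]
Since $u=g$ on $\partial D$, it follows that $|\ell'|\le(\mathcal E+C)r^s$ on $\partial D\cap B_r$. Every line parallel to $e$ that meets $B_{r/2}$ also meets this set. Hence $|\ell'|\le3(\mathcal E+C)r^s$ on $B_r$. So the function
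\[
v=u-\ell_{0,r}-a\,y\cdot e=u-\ell+\ell'
\]
satisfies $|v|\le4(\mathcal E+C)r^s$ on $\Dbar\cap B_r$ and $|v|\lesssim r^s$ on $\partial D\cap B_r$. The rescaled Lemma~\ref{l:flat} gives \eqref{e:iter}.

As $u$ is bounded, iteration of \eqref{e:iter} shows that $\mathcal E(x,r)\lesssim1$ for $x\in\partial D$. Now let $x\in D$, let $x^*$ be a nearest boundary point and $\delta=|x-x^*|$. If $r\ge\delta/2$, then $B(x,r)\subset B(x^*,3r)$, and we are done. If $r<\delta/2$, note that $u$ differs from an affine function by $O(\delta^s)$ in $B(x,\delta)$. By harmonicity, $|\nabla^2u|\lesssim\delta^{s-2}$ in $B(x,r)$, so $\mathcal E(x,r)\lesssim(r/\delta)^{2-s}\le1$.

We now apply Lemma~\ref{l:ext} with $E=\Dbar$ and $r_0=1$. Fix a large constant $K$. If $|u-g|\le Kr^s$ on $\Dbar\cap B(x,r)$, put $U_{x,r}=\ell_{x,r}$. Otherwise, let $U_{x,r}$ attain the minimum in $\mathcal E(x,r)$. Hypothesis (a) holds, and (b) holds for neighbors of the first kind. So it suffices to show that pairs of the second kind are thick.

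This is clear if $\operatorname{dist}(x,\partial D)\ge r/4$. Otherwise, take $x^*\in\partial D$ with $|x-x^*|<r/4$. Lemma~\ref{l:growth} gives $m_s(x^*,2r)\gtrsim Kr^s$, hence $\beta(x^*,2r)\lesssim1/K$ by \eqref{e:B}. If $K$ is large, then both inclusions in \eqref{e:flat}, and the fact that $x\in\Dbar$, show that $D$ contains $B(x+re/8,r/16)$. This proves sufficiency.

\subsection{Proof of Theorem~\ref{t:B}: necessity}
Assume $(S_s)$ and let $x\in\partial D$; we take $x=0$. There is a function $u$, harmonic in $D$ and equal to $|\zeta|^s$ on $\partial D$, whose norm in $\La^s$ is bounded independently of $x$. Then $u\ge0$ on $\Dbar$, and $m=m_s(0,r)$ is the supremum of $u$ over $D\cap B_r$. Since $u(0)=0$, there is a linear function $\ell(y)=a\,y\cdot e$, with $a\ge0$ and $|e|=1$, such that $|u-\ell|_{0,r}\le C_1r^s$.

If $m\le(2C_1+1)r^s$, then \eqref{e:B} holds because $\beta\le1$. Otherwise, $ar\ge m/2$, and the convex set $B_r\cap\{\ell>(C_1+1)r^s\}$ meets $D$. It does not meet $\partial D$, since $u\le r^s$ on $\partial D\cap B_r$. Therefore it lies in $D$. Also, $\ell\ge-C_1r^s$ on $D\cap B_r$. Consequently,
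\[
\beta(0,r)\le\frac{(C_1+1)r^s}{ar}\le\frac{2(C_1+1)r^s}{m},
\]
which is \eqref{e:B}.

\section{Proof of Theorem~\ref{t:C}}

The implication (ii)$\Rightarrow$(i) is the classical theorem on analyticity up to the boundary \cite{MN}. Assume (i). The solution $\psi$ of \eqref{e:P} with $L=\Delta$ and $f=-1$ is analytic near $\Dbar$ and, after a cutoff, is a defining function. By \eqref{e:conn}, it suffices to show that there are no critical points. Suppose that the origin is critical, and put $q=q_0$, so that $\Delta q=-1$.

Let $g_N(y)=|y|^{2N}$, $N\ge2$. We claim that
\begin{equation}\label{e:van}
Hg_N(y)=O(|y|^{2N})\quad\text{as }y\to0,\ y\in D,
\end{equation}
with a constant that may depend on $N$. The function $Hg_N-g_N$ solves \eqref{e:P} with a homogeneous polynomial $f$ of degree $2N-2$. If $q$ is indefinite, then \eqref{e:van} is obtained in the proof of Lemma~\ref{l:fis} for any noninteger $s>2N$; for such $s$, that proof uses only polynomial data. If $q\le0$, apply Lemma~\ref{l:cone}(c) with $t=2N$. Near the origin, $D$ lies in $\{q(y)\ge-\eps|y|^2\}$, so a multiple of $\Phi$ majorizes $|Hg_N-g_N|$ there by the maximum principle.

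By \eqref{e:conn}, near the origin $D$ is a union of components of the semianalytic set $\{\psi>0\}$, hence it is semianalytic. The curve selection lemma \cite{Lo} provides a real analytic map $\sigma:(-1,1)\to\R^d$ with $\sigma(0)=0$ and $\sigma(\tau)\in D$ for $\tau>0$.

Let $X$ be the Fr\'echet space of real entire functions. Let $X_n$ consist of those $g\in X$ for which $(Hg)\circ\sigma$ extends from $(0,1/n)$ to a holomorphic function bounded by $n$ in the disc $|\tau|<1/n$. These sets are convex and symmetric. They are closed by the maximum principle and Montel's theorem, and they cover $X$ by (i). By Baire's theorem, some $X_n$ is a neighborhood of zero. Hence there exist $C$ and $R$, independent of $N$, such that the extension of $(Hg_N)\circ\sigma$ is bounded by $CR^{2N}$ in that disc. By \eqref{e:van} and the Schwarz lemma,
\[
Hg_N(\sigma(\tau))\le C(nR\tau)^{2N},\qquad 0<\tau<1/n.
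\]

On the other hand, a single point has zero harmonic measure. So there is $r_0>0$ such that the set $F=\partial D\setminus B_{r_0}$ has positive harmonic measure throughout the component of $D$ that contains the arc. Therefore
\[
r_0^{2N}\,\omega^{\sigma(\tau)}(F)\le C(nR\tau)^{2N}.
\]
Letting $N\to\infty$, we obtain $r_0\le nR\tau$ for all small $\tau>0$. This contradiction proves the theorem.

\end{document}
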